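\documentclass[11pt]{article}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newcommand{\KK}{\mathbb K}
\newcommand{\GG}{\mathbb G}
\newcommand{\FF}{\mathbb F}
\newcommand{\kk}{\mathbf k}
\newcommand{\nn}{\mathbf n}
\newcommand{\cO}{\mathcal O}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\sgn}{sgn}

\title{Total Currents and Defining Relations\\ of Truncated Shifted Yangians}
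\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The kernel of the realization of a shifted Yangian by difference operators is
shown to be generated by the relations that make its Cartan series polynomial.
This holds for every simple Lie algebra, every shift and all values of the
parameters, and also for shifted quantum affine algebras when $q$ is not a root
of unity. It proves the conjectured presentation of quantized Coulomb branches
of quiver gauge theories of finite type. The proof writes elements of the
algebra as integrals of products of total currents and works with the
symmetrized kernels given by the Hopf pairing.
\end{abstract}

\section{Introduction}

Many algebras in the theory of integrable systems are given by explicit
operators, and finding all relations between these operators is a separate
problem. Gerasimov, Kharchev, Lebedev and Oblezin \cite{GKLO} realized the
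Yangian of a simple Lie algebra by difference operators, in such a way that
certain Cartan series $A_i(u)$ become polynomials. Kamnitzer, Webster, Weekes
and Yacobi \cite{KWWY} extended this realization to shifted Yangians in order
to quantize slices in the affine Grassmannian. Its image is called a truncated
shifted Yangian. It was later identified with the quantized Coulomb branch of a
quiver gauge theory \cite{BFN,W,NW}.

The coefficients of the negative powers of $u$ in $A_i(u)$ lie in the kernel of
the realization, and it was conjectured that they generate it. For dominant
shifts this statement goes back to \cite{KWWY}, where it is deduced from a
conjecture on the reducedness of certain schemes. For arbitrary shifts it is
formulated in \cite[Appendix~B]{BFN}. Finkelberg and Tsymbaliuk
\cite[Section~8]{FT} made the corresponding conjecture for shifted quantum
affine algebras.

In type $A$ with dominant shift, the Yangian statement was proved in
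\cite{KMWY} by establishing reducedness. It is closely related to the
presentation of finite $W$-algebras by Brundan and Kleshchev \cite{BK}; see
\cite{FT2} for further results in type $A$. To our knowledge both conjectures
have remained open in general, and two definitions of truncation are in use:
the quotient by the explicit relations \cite{H,HZ}, and the image in difference
operators \cite{KTWWY,VV}. The argument through reducedness cannot work in all
types, because reducedness can fail (see \cite{BHY} and Section~\ref{concl}).

Our approach has a parallel in the theory of Bethe vectors. To compute
their scalar products, Belliard, Pakuliak and Ragoucy \cite{BPR} write them as
integral transforms of products of total currents, and replace the commutation
of two such products by their Hopf pairing. A problem of reordering
noncommuting generators thereby becomes a problem about symmetrized kernels.
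We use such kernels to study the elements of a two-sided ideal. Inserting a
coefficient of $A_i(u)$ into a product of total currents multiplies the kernel
by an explicit residue, while the leading coefficients of the corresponding
difference operator are values of the symmetrized kernel. The conjectures
reduce to an equality of two modules over a commutative ring, which can be
checked one point at a time.

In this way we prove both conjectures. The main result is
Theorem~\ref{main}. It also covers a class of Kac--Moody algebras, and
Theorem~\ref{graphs} extends it to arbitrary quivers with generic masses.
Several of our tools are known. Symmetrized kernels form the Feigin--Odesskii
shuffle algebra \cite{E}, and their restriction to strings goes back to
\cite{FS}. The relation of these restrictions to difference operators appears
in \cite{FT2,T}. Our local analysis uses the multisegments of Zelevinsky
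\cite{Z}, and was guided by the local description of Coulomb branches in
\cite{KTWWY,VV}. The new step is Proposition~\ref{key}.

\section{Truncated algebras and difference operators}

\subsection{Total currents}

Let $\KK$ be an algebraically closed field of characteristic zero. Extension of
scalars does not affect injectivity, so our results also hold over
$\mathbb C(q)$. We treat two cases together:
\[
\text{rational: }\ \GG=(\KK,+),\quad z[n]=z+n/2;\qquad
\text{trigonometric: }\ \GG=\KK^\times,\quad z[n]=q^nz,
\]
where $q\in\KK^\times$ is not a root of unity. Let $\cO_n$ be the ring of
regular functions on $\GG^n$, that is, of polynomials or Laurent polynomials.

Let $(c_{ij})_{i,j\in I}$ be a symmetrizable generalized Cartan matrix, with
$I=\{1,\dots,|I|\}$, positive integer symmetrizers $d_i$, and
$b_{ij}=d_ic_{ij}=b_{ji}$. We assume
\begin{equation}\label{cartan}
b_{ij}\in\{0,-\max(d_i,d_j)\},\qquad i\ne j.
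\end{equation}
This holds in all finite types, in all affine types except $A_1^{(1)}$, and
whenever $c_{ij}\in\{0,-1\}$ for all $i\neq j$.

A total current $X(z)$ is a linear map $f\mapsto\oint f(z)X(z)$ from $\cO_1$ to
an algebra. Its values on monomials are its modes. An identity between products
of currents means the identities obtained by integrating it against all regular
kernels. We use currents $X_i^+=F_i$ and $X_i^-=E_i$; the sign will record the
direction of a shift. They satisfy
\begin{gather}
(z-z'[\mp b_{ij}])\,X_i^\pm(z)X_j^\pm(z')
 =(z[\mp b_{ij}]-z')\,X_j^\pm(z')X_i^\pm(z),\label{quad}\\
\Sym_{z_1,\dots,z_N}\sum_{k=0}^N(-1)^k\binom Nk_{\!i}
X_i^\pm(z_1)\cdots X_i^\pm(z_k)X_j^\pm(z')X_i^\pm(z_{k+1})\cdots X_i^\pm(z_N)=0.
\label{serre}
\end{gather}
In \eqref{serre} we have $i\ne j$ and $N=1-c_{ij}$. The binomial coefficients
are ordinary in the rational case and $q^{d_i}$-binomial in the trigonometric
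case.

Fix integers $m_i\ge0$ and a commutative $\KK$-algebra $\kk$ without zero
divisors, which will contain the parameters. Take variables $w_{i,r}$,
$1\le r\le m_i$. Let $\Gamma_0$ be the ring of regular functions of these
variables that are symmetric for each $i$. In the rational case put
$\Gamma=\kk\otimes\Gamma_0$, and let $\FF$ be the fraction field of
$\kk[w_{i,r}]$. In the trigonometric case we also adjoin the elements
$\kappa_i=\prod_rw_{i,r}^{1/2}$ to $\Gamma$, and all $w_{i,r}^{1/2}$ to $\FF$.

The algebra $\cD$ of difference operators is generated by $\FF$ and commuting
invertible elements $D_{i,r}$, where
$D_{i,r}w_{i,r}=w_{i,r}[2d_i]D_{i,r}$ and $D_{i,r}$ commutes with $\kk$ and the
other variables. In the trigonometric case
$D_{i,r}w_{i,r}^{1/2}=q^{d_i}w_{i,r}^{1/2}D_{i,r}$. The monomials $D^\lambda$,
with $\lambda=(\lambda_{i,r})$ an integer vector, form a basis of $\cD$ as a
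left vector space over $\FF$.

\subsection{Shifted Yangians}

Let the Cartan matrix be of finite type. Choose monic polynomials
$Z_i(u)\in\kk[u]$ and put $\mu_i=\deg Z_i-\sum_jc_{ji}m_j$. The roots of $Z_i$
may be independent variables or arbitrary numbers. The shifted Yangian $Y_\mu$
is generated over $\kk$ by the modes of $X_i^\pm$ and the commuting coefficients
of series $H_i(u)=u^{\mu_i}(1+O(u^{-1}))$. The relations are the rational
versions of \eqref{quad} and \eqref{serre}, together with
\begin{gather}
(u-z[\pm b_{ij}])\,X_j^\pm(z)H_i(u)=(u[\pm b_{ij}]-z)\,H_i(u)X_j^\pm(z),
\label{HX}\\
\Big[\oint fE_i,\oint gF_j\Big]=\delta_{ij}\res_u f(u)g(u)H_i(u).\label{EF}
\end{gather}
Here and below $\res_u$ is the coefficient of $u^{-1}$ in the expansion at
infinity.

Since the Cartan matrix is invertible, there are unique series
$A_i(u)=u^{m_i}(1+O(u^{-1}))$ with
\begin{equation}\label{HA}
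H_i(u)=Z_i(u)\frac{\prod_{j\ne i}A_{ji}(u)}{A_i(u[d_i])A_i(u[-d_i])},\qquad
A_{ji}(u)=\prod_{k=1}^{-c_{ji}}A_j\big(u[d_j(1-c_{ji}-2k)]\big).
\end{equation}
They differ from the series of \cite{KWWY,BFN,NW} by a factor $u^{m_i}$ and a
shift of $u$. They commute with $X_j^\pm$ for $j\ne i$, and
\begin{equation}\label{AX}
(u-z[\mp d_i])\,X_i^\pm(z)A_i(u)=(u-z[\pm d_i])\,A_i(u)X_i^\pm(z).
\end{equation}
Indeed, multiplying $A_i(u)$ by $(u-z[\pm d_i])/(u-z[\mp d_i])$ changes the
right hand sides of \eqref{HA} by exactly the factors prescribed by \eqref{HX},
and the solution of \eqref{HA} is unique.

\begin{definition}
The truncation ideal $J\subset Y_\mu$ is the two-sided ideal generated by the
coefficients of the negative powers of $u$ in the series $A_i(u)$.
\end{definition}

By \cite{GKLO,KWWY,BFN,NW} there is a homomorphism $\Phi\colon Y_\mu/J\to\cD$
with $\Phi(A_i(u))=\prod_r(u-w_{i,r})$ and
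\begin{equation}\label{Phi}
\Phi\Big(\oint fX_i^\pm\Big)=\sum_{r=1}^{m_i}f(w_{i,r}[\pm d_i])\,
C^\pm_{i,r}\,D_{i,r}^{\pm1},\qquad C^\pm_{i,r}\in\FF\setminus\{0\}.
\end{equation}
One may take
\[
C^+_{i,r}=\frac{\prod_{j>i}A_{ji}(w_{i,r}[d_i])}{\prod_{s\ne r}(w_{i,r}-w_{i,s})},
\qquad
C^-_{i,r}=-\frac{Z_i(w_{i,r}[-d_i])\prod_{j<i}A_{ji}(w_{i,r}[-d_i])}
{d_i\prod_{s\ne r}(w_{i,r}-w_{i,s})},
\]
but we shall use only the fact that these coefficients are nonzero.

\subsection{Shifted quantum affine algebras}

The adjoint shifted quantum affine algebra $U_\mu$ of \cite{FT} has currents
satisfying the trigonometric versions of \eqref{quad} and \eqref{serre}. Its
commutative Cartan part is generated by two series $\psi_i^\pm(u)$ for each
$i$, which satisfy \eqref{HX}, and by invertible elements $\phi_i^\pm$ that
$q$-commute with the currents. Commutators of modes of $E_i$ and $F_j$ lie in
the Cartan part. After the parameters are adjoined, the analogue of \eqref{HA}
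defines series $A_i^\pm(u)=\sum_{s\ge0}A^\pm_{i,\pm s}u^{\mp s}$ with
$A^\pm_{i,0}=(\phi_i^\pm)^{-1}$. The truncation ideal $J$ of
\cite[Section~8]{FT} is generated by
\[
A^\pm_{i,\pm s}\ \ (s>m_i),\qquad
A^-_{i,-s}-(-1)^{m_i}A^+_{i,m_i-s}\ \ (0\le s\le m_i),\qquad
A^+_{i,0}A^+_{i,m_i}-(-1)^{m_i}.
\]
For $m_i=0$ the last relation determines $\phi_i^+$ only up to sign, and we
read it as $\phi_i^+=1$.

In $U_\mu/J$ put $A_i(u)=\phi_i^+u^{m_i}A_i^+(q^{-d_i}u)$ and
$\kappa_i=q^{d_im_i/2}\phi_i^+$. Then $A_i(u)$ is a monic polynomial with
$A_i(0)=(-1)^{m_i}\kappa_i^2$, so the Cartan part is an image of $\Gamma$.
Relation \eqref{AX} follows as before. The homomorphism of \cite[Section~7]{FT}
factors through $U_\mu/J$ and has the form \eqref{Phi}.

\subsection{Common properties}

The following definition lists all that we need to know about $Y_\mu/J$ and
$U_\mu/J$. It makes sense for any matrix satisfying \eqref{cartan}. From now on
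$A_i(u)=\prod_r(u-w_{i,r})\in\Gamma_0[u]$.

\begin{definition}\label{tca}
A truncated current algebra is a $\kk$-algebra $\cY$ generated by an image of
$\Gamma$ and the modes of currents $X_i^\pm$, together with a homomorphism
$\Phi\colon\cY\to\cD$, such that:
\begin{enumerate}\itemsep=0pt
\item[(a)] relations \eqref{quad} and \eqref{serre} hold;
\item[(b)] $A_i(u)$ satisfies \eqref{AX} and commutes with $X_j^\pm$ for
$j\ne i$, and in the trigonometric case
$X_j^\pm\kappa_i=q^{\pm d_i\delta_{ij}}\kappa_iX_j^\pm$;
\item[(c)] commutators of modes of $X_i^+$ and $X_j^-$ lie in the image of
$\Gamma$;
\item[(d)] $\Phi$ is the identity on $\Gamma$ and has the form \eqref{Phi} on
the currents.
\end{enumerate}
\end{definition}

We are going to prove that $\Phi$ is always injective.

\section{Integral presentation and pairing}

\subsection{Symmetrized kernels}

A letter is a pair $\alpha=(i,\varepsilon)$ with $\varepsilon=\pm$, and
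$X_\alpha=X_i^\varepsilon$. The content $\nn=(n_\alpha)$ of a word
$\bar\alpha=(\alpha_1,\dots,\alpha_n)$ counts the occurrences of each letter.
Let $\cT_\nn$ be the direct sum of copies of $\cO_n$ indexed by the words of
content $\nn$. We write $[\bar\alpha;f]$ for the element $f$ of the summand
$\bar\alpha$, and put
\begin{equation}\label{int}
X[\bar\alpha;f]=\oint f(z_1,\dots,z_n)\,X_{\alpha_1}(z_1)\cdots X_{\alpha_n}(z_n).
\end{equation}
If the kernel has coefficients in $\Gamma$, they are placed on the left.

Let $\cY_n$ be the left $\Gamma$-span of the integrals with at most $n$
currents, and let $\cY_{-1}=0$. By property (b), expanded at $u=\infty$,
elements of $\Gamma$ can be moved to the left through currents at the cost of
changing the kernel. Hence the $\cY_n$ form an exhaustive algebra filtration.

For letters $\alpha=(i,\pm)$ and $\beta=(j,\pm)$ of the same sign define
\begin{equation}\label{zeta}
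\zeta_{\alpha\alpha}(z,z')=\frac{z[\mp2d_i]-z'}{z-z'},\qquad
\zeta_{\alpha\beta}(z,z')=\sgn(j-i)\,(z[\mp b_{ij}]-z')\quad\text{if }b_{ij}<0.
\end{equation}
For all other pairs of letters put $\zeta_{\alpha\beta}=1$. For letters of the
same sign we then have, after clearing denominators,
\begin{equation}\label{exch}
\zeta_{\beta\alpha}(z',z)\,X_\alpha(z)X_\beta(z')
=\zeta_{\alpha\beta}(z,z')\,X_\beta(z')X_\alpha(z).
\end{equation}
This is \eqref{quad}, or \eqref{serre} when $b_{ij}=0$.

Let $\Lambda_\nn$ be the ring of regular functions of $n_\alpha$ variables for
each letter $\alpha$, symmetric in the variables of each letter. Then $\cT_\nn$
is a finitely generated $\Lambda_\nn$-module. The \emph{symbol} of
$[\bar\alpha;f]$ is
\begin{equation}\label{symbol}
\Sigma[\bar\alpha;f]=\Sym\Big(f(z_1,\dots,z_n)
\prod_{a<b}\zeta_{\alpha_a\alpha_b}(z_a,z_b)\Big)\in\Lambda_\nn,
\end{equation}
where $\Sym$ sums over the permutations of variables with equal letters. The
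simple poles cancel in this sum. The map $\Sigma$ is $\Lambda_\nn$-linear, and
we denote its image by $\cS_\nn$.

In the trigonometric case, the Hopf pairing of an integral of currents $F$ with
a product of currents $E$ is an expansion of its symbol divided by a fixed
nonzero function. For $\mathfrak{gl}_3$ this is the pairing formula of
\cite[Section~5.2]{BPR} integrated against $f$; see \cite{E} for the general
case. The next statement thus expresses the nondegeneracy of the pairing.

\begin{proposition}\label{nondeg}
If all letters of $\nn$ have the same sign, then the kernel of $\Sigma$ is
spanned by the consequences of \eqref{quad} and \eqref{serre}.
\end{proposition}

Results of this kind are known; see \cite{E,NT} for finite types, and
\cite{N,HN} for Kac--Moody types. We need it for numerical $q$ and in the
rational case, so a proof is given in Subsection~\ref{pfnondeg}.

\begin{lemma}\label{drop}
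Let $T\in\Gamma\otimes\cT_\nn$ and $n=\sum n_\alpha$. If $\Sigma T=0$, then
$X T\in\cY_{n-1}$.
\end{lemma}

\begin{proof}
Move the positive letters to the left of the negative ones. This does not
change the symbol, and by (c) it changes $XT$ by an element of $\cY_{n-1}$. On
words ordered in this way, $\Sigma$ is the tensor product over $\KK$ of the
identity of $\Gamma$ and the symbol maps for the two signs. Its kernel is
spanned by tensors in which one factor has zero symbol. By
Proposition~\ref{nondeg} their integrals vanish.
\end{proof}

\subsection{Leading coefficients of difference operators}

We say that an integer vector $\lambda=(\lambda_{i,r})$ has content $\nn$ if
$n_{(i,\pm)}=\sum_r\max(\pm\lambda_{i,r},0)$. To each nonzero $\lambda_{i,r}$,
of sign $\varepsilon$, attach the string
\begin{equation}\label{string}
w_{i,r}[\varepsilon d_i],\quad w_{i,r}[3\varepsilon d_i],\quad\dots,\quad
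w_{i,r}[(2|\lambda_{i,r}|-1)\varepsilon d_i].
\end{equation}
Let $\ev_\lambda\colon\Gamma\otimes\Lambda_\nn\to\FF$ be the substitution of
these strings for the variables of the letters $(i,\varepsilon)$.

\begin{lemma}\label{lead}
Let $\sum|\lambda_{i,r}|=n=\sum n_\alpha$ and $T\in\Gamma\otimes\cT_\nn$. The
coefficient of $D^\lambda$ in $\Phi(XT)$ is zero unless $\lambda$ has content
$\nn$. In that case it equals $C_\lambda\ev_\lambda(\Sigma T)$, where
$C_\lambda\ne0$ does not depend on $T$.
\end{lemma}

\begin{proof}
Substitute \eqref{Phi} into \eqref{int}. A product of $n$ elementary shifts
equals $D^\lambda$ only if no two of them cancel, which gives the first claim.
Such products correspond to the orderings $z_1,\dots,z_n$ of the values
\eqref{string} that keep the order within each string. An ordering with word
$\bar\alpha$ contributes $f(z_1,\dots,z_n)W$, where $W\ne0$ is a product of
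shifted coefficients $C^\pm_{i,r}$.

These are exactly the orderings for which
$\prod_{a<b}\zeta_{\alpha_a\alpha_b}(z_a,z_b)\ne0$. So it suffices to show that
$W/\prod_{a<b}\zeta$ is the same for all of them. Apply $\Phi$ to \eqref{exch},
or to (c) for opposite signs, and take the coefficient of a product of shifts
in two different variables. Since the kernel is arbitrary, the resulting
identity and its shifts say that $W/\prod\zeta$ is unchanged when two neighbours
from different strings are exchanged. Such exchanges connect all the orderings.
\end{proof}

\section{Local structure of the symmetrized kernels}

\subsection{Steps and segments}

A \emph{site} is a pair $v=(i,a)\in I\times\GG$. A \emph{step} is a pair
$p=(\alpha,a)$ with $\alpha=(i,\varepsilon)$ and $a\in\GG$. It starts at the
site $(i,a[-\varepsilon d_i])$ and ends at the site $(i,a[\varepsilon d_i])$.
Its successor is $(\alpha,a[2\varepsilon d_i])$. An orbit of the successor map
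is a \emph{row}. A \emph{segment} is a nonempty sequence $s=(p_1,\dots,p_l)$ of
successive steps. It starts where $p_1$ starts and ends where $p_l$ ends.

Near $a\in\GG$ we use the local coordinate $\xi$ given by $z=a+\xi$ or
$z=a(1+\xi)$. Translations of $\GG$ preserve these coordinates. Since $[1]$ is a
translation of infinite order and $\mathbb Q$ is divisible, there is a
homomorphism $\hgt\colon\GG\to\mathbb Q$ with $\hgt(a[1])=\hgt(a)+1$. The
\emph{height} of the step $p$ is $\varepsilon\hgt(a)+d_i$.

For $p=(\alpha,a)$ and $p'=(\beta,a')$, let $\zeta_{pp'}(\xi,\xi')$ be the germ
of $\zeta_{\alpha\beta}$ at $(a,a')$. We draw an arrow $p\to p'$ if $p\neq p'$
and $\zeta_{\alpha\beta}(a,a')=0$.

\begin{lemma}\label{arrows}
\begin{enumerate}\itemsep=0pt
\item[\rm(i)] Up to a unit, $\zeta_{pp'}$ equals $(\xi-\xi')^{-1}$ if $p=p'$,
equals $\xi-\xi'$ if $p\to p'$, and equals $1$ otherwise.
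\item[\rm(ii)] Arrows join steps of the same sign. Within a row, $p\to p'$
exactly when $p$ is the successor of $p'$.
\item[\rm(iii)] Let $p\to p'$ join different rows, with nodes $i$ and $j$, and
let $p^\sharp$ be the $(-c_{ij})$-th successor of $p$. Then $p'\to p^\sharp$. If
a segment contains $p$ and its last step is at least as high as $p'$, then it
contains $p^\sharp$.
\end{enumerate}
\end{lemma}

\begin{proof}
Everything but the last sentence is read off from \eqref{zeta}. Let the last
step be the $k$-th successor of $p$. The condition on heights is
$(2k+1)d_i\ge -b_{ij}+d_j$. By \eqref{cartan} we have $d_j>-b_{ij}-d_i$.
Therefore $(2k+2)d_i>-2b_{ij}$, that is, $k\ge-c_{ij}$.
\end{proof}

A maximal ideal of $\Lambda_\nn$ is the same as a multiset $x$ of $n$ steps with
content $\nn$. A hat will denote completion at this ideal. The ring
$\widehat\Lambda$ consists of the power series in the local coordinates that are
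symmetric in the variables of equal steps. The module $\widehat\cT$ is the
direct sum of copies of $\KK[[\xi_1,\dots,\xi_n]]$ indexed by the orderings
$\bar p$ of $x$, and we write its elements as $[\bar p;f]$. The completed map
$\Sigma$ is given by \eqref{symbol}, with the germs $\zeta_{p_ap_b}$ and with
symmetrization over equal steps. Its image is $\widehat\cS$.

\subsection{Standard kernels}

Fix a total order on all steps such that, among steps of one sign, higher steps
come first. Order the segments by their last steps. Among segments with the same
last step, shorter ones come first.

A \emph{multisegment} $M$ of $x$ is a multiset of segments whose union, with
multiplicities, is $x$. We write $M'>M$ if, at the first segment whose
multiplicities in $M$ and $M'$ differ, $M'$ has the \emph{smaller} multiplicity.
Attach a variable $y_s$ to each member $s$ of $M$, with separate variables for
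copies of the same segment. Let $\Lambda_M$ be the ring of power series in the
$y_s$ that are symmetric under permutations of copies. Setting the coordinates
of all steps of $s$ equal to $y_s$ defines a homomorphism
\[
\varphi_M\colon\widehat\Lambda\to\Lambda_M .
\]

Go through the distinct segments of $M$ in order, and for a segment
$(p_1,\dots,p_l)$ of multiplicity $k$ write down $p_1^kp_2^k\cdots p_l^k$. We
call this subword a \emph{group}, and its parts $p_r^k$ \emph{blocks}. The
resulting ordering of $x$ is denoted by $\bar p_M$. Let $\omega_M$ be the
product of $\zeta_{p_ap_b}^{-1}$ over the pairs $a<b$ in a common block. By
Lemma~\ref{arrows}(i) it is a power series.

If a series $\rho$ is symmetric in each block, let $\rho|_M\in\Lambda_M$ be the
result of substituting into every block the variables $y_s$ of the copies of its
segment. Conversely, we regard $h\in\Lambda_M$ as a function of the first blocks
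of the groups, and put
\[
T_M(h)=[\bar p_M;h\,\omega_M].
\]

\begin{proposition}\label{local}
There are elements $\theta_M\in\Lambda_M$, each equal to a unit times a product
of differences of distinct variables $y_s$, with the following properties.
\begin{enumerate}\itemsep=0pt
\item[\rm(i)] $\varphi_{M'}\Sigma[\bar p_M;f]=0$ for all $f$ and all $M'>M$. If
$\rho$ is symmetric in each block, then
$\varphi_M\Sigma[\bar p_M;\rho\,\omega_M]=\theta_M\,\rho|_M$.
\item[\rm(ii)] If $R\in\widehat\cS$ and $\varphi_{M'}R=0$ for all $M'>M$, then
$\varphi_MR\in\theta_M\Lambda_M$.
\item[\rm(iii)] Every element of $\widehat\cS$ has a unique expression
$\sum_M\Sigma T_M(h_M)$ with $h_M\in\Lambda_M$.
\end{enumerate}
\end{proposition}

\begin{example}
Let $x$ consist of a step $p$ and its successor $p^+$. The larger multisegment
has the single segment $(p,p^+)$. Its word is $pp^+$ and its $\theta$ is a unit.
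The smaller one has two segments of length one. Its word is $p^+p$ and its
$\theta$ is a unit times $y-y'$. So (iii) splits a series in two variables into
its value on the diagonal and a multiple of the equation of the diagonal.
\end{example}

\begin{proof}
(i) A term of $\varphi_{M'}\Sigma[\bar p;f]$ corresponds to an assignment of the
places of $\bar p$ to the steps of the members of $M'$. The term vanishes unless
the steps of each member occur from left to right in their natural order. Call
such assignments admissible.

Consider an admissible assignment with $\bar p=\bar p_M$ and $M'\ge M$. Let $s$
be the first segment of $M$, and $k$ its multiplicity. Its last step $p^*$ is
the first step of $x$ in our order, so the successor of $p^*$ is not in $x$. The
last block of the first group is therefore assigned to $k$ members of $M'$ that
end with $p^*$. By admissibility all their steps lie in the first group, so each
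of them equals $s$ or precedes it. But $M'\ge M$ has no segment preceding $s$,
and has at most $k$ copies of $s$. Hence it has exactly $k$ copies, and they fill
the first group. Removing this group and repeating the argument, we find that
$M'=M$ and that each group is filled by the copies of its own segment.

For the kernel $\rho\,\omega_M$ all these assignments give the same value,
namely $\rho|_M$ times the product of the $\zeta$ between different blocks. This
defines $\theta_M$. Pairs of blocks in one group contribute units. Two members
$s$, $s'$, with $s$ strictly preceding $s'$, contribute a unit times
$(y_s-y_{s'})^{n(s,s')}$, where
\[
n(s,s')=\#\{\text{arrows from $s$ to $s'$}\}-\#(s\cap s').
\]
If $s$ and $s'$ lie in different rows, this is nonnegative. If they lie in one
row, number its steps by consecutive integers and write $s=[a,b]$,
$s'=[a',b']$. Either $b'<b$, or $b'=b$ and $a'<a$. In both cases
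\[
n(s,s')=\#([a-1,b-1]\cap s')-\#([a,b]\cap s')=
\begin{cases}1,&a'\le a-1\le b'<b,\\0,&\text{otherwise.}\end{cases}
\]

(ii) Distinct differences are coprime and $\theta_M$ is symmetric. So it is
enough to show that $\varphi_MR$ vanishes to order at least $n(s,s')$ along
$y_s=y_{s'}$.

Suppose that $s$, $s'$ lie in one row and $n(s,s')=1$. Replace them by their
union $[a',b]$ and their intersection $[a,b']$, omitting the latter if it is
empty. The new segments and $s'$ all come after $s$, so we get a multisegment
$M'>M$. The restriction of $\varphi_MR$ to $y_s=y_{s'}$ is a specialization of
$\varphi_{M'}R=0$.

Suppose that $s$, $s'$ lie in different rows. No admissible term has a pole along
$y_s=y_{s'}$. Take an arrow $p\to p'$ with $p\in s$ and $p'\in s'$. By
Lemma~\ref{arrows}(iii), $p^\sharp\in s$. If $p$ stands to the left of $p'$, the
factor $\zeta_{pp'}$ gives a zero. Otherwise $p'$ stands to the left of $p$,
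hence to the left of $p^\sharp$, and $\zeta_{p'p^\sharp}$ gives a zero.
Different arrows give different factors, so each term has at least $n(s,s')$
zeros.

(iii) Go through the multisegments in decreasing order. By (i) and (ii), at each
stage there is exactly one $h_M$ for which subtracting $\Sigma T_M(h_M)$ makes
$\varphi_M$ vanish, and the larger multisegments are not affected. The final
remainder is zero, because $\varphi_M$ is injective when all segments of $M$
have length one.
\end{proof}

\subsection{Proof of Proposition \ref{nondeg}}\label{pfnondeg}

Let $\cU$ be the quotient of $\cT_\nn$ by the consequences of \eqref{quad} and
\eqref{serre}. They form a $\Lambda_\nn$-submodule. It is standard that they have
zero symbol (cf.\ \cite{E}), and only the opposite inclusion is used in this
paper. We prove that $\Sigma$ is injective on $\cU$. We take the sign $+$; for
the other sign replace $[n]$ by $[-n]$.

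\emph{One letter.} Relation \eqref{quad} says that
\begin{equation}\label{same}
[\bar\alpha;(z_a-z_{a+1}[-2d_i])\,g]=0\qquad
\text{if $g$ is symmetric in $z_a,z_{a+1}$.}
\end{equation}
These kernels form the image of $\tau_a-1$, where
\[
\tau_a=1-\frac{z_a-z_{a+1}[-2d_i]}{z_a-z_{a+1}}\,(1-\sigma_a)
\]
and $\sigma_a$ is the transposition. The Demazure--Lusztig operators $\tau_a$
define an action of the symmetric group in the rational case, and of its Hecke
algebra with parameter $q^{-2d_i}$ in the trigonometric case. Both actions are
semisimple, and their invariants are the symmetric functions. Hence every kernel
is equivalent in $\cU$ to a symmetric one. The symbol of a symmetric kernel $f$
is $f\Sym\prod\zeta$. The second factor is nonzero, since exactly one of its
terms survives on a single string. This proves the claim for one letter.

In general it suffices to prove injectivity on each completion $\widehat\cU$. By
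Proposition~\ref{local}(iii), it is enough to show that every element of
$\widehat\cU$ has the form $\sum T_M(h_M)$. Such elements form a closed subspace,
being a continuous image of the linearly compact space $\bigoplus\Lambda_M$. So
whenever we cut a word in two, we may assume that its kernel is a product. Below,
a combination of words means a sum with arbitrary power series kernels, and
variables move together with their steps.

\emph{Exchanges.} If $p\ne p'$ and there is no arrow $p'\to p$, then
\eqref{exch} gives
\begin{equation}\label{move}
[\cdots pp'\cdots;f]=[\cdots p'p\cdots;f\,\zeta_{pp'}/\zeta_{p'p}].
\end{equation}
The new factor lies in the maximal ideal if $p\to p'$, and is a unit otherwise.

\emph{A repeated step.} Let $p^+$ be the successor of $p$. Any kernel on the word
$ppp^+$ can be written as $(z_1-z_2[-2d_i])(g_0+(\xi_2-\xi_3)g_1)$, with
$g_0,g_1$ symmetric in $\xi_1,\xi_2$, because the first factor is a unit. The
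term with $g_0$ vanishes by \eqref{same}. The other term is the right hand side
of \eqref{move} for the pair $p^+p$. Thus
\begin{equation}\label{repeat}
[\cdots ppp^+\cdots;f]=[\cdots pp^+p\cdots;f']\qquad\text{for some }f'.
\end{equation}

\emph{The Serre relation.} Let $p_k\to p$ join different rows, and let
$(p_k,\dots,p_r)$ be the segment with $p_r=p_k^\sharp$. The arrows among these
steps form a single cycle $p_k\to p\to p_r\to p_{r-1}\to\dots\to p_k$. We claim
that the word $p\,p_k\cdots p_r$, with any kernel, is a combination of its other
rotations
\begin{equation}\label{rot}
p_t\cdots p_r\;p\;p_k\cdots p_{t-1},\qquad k\le t\le r.
\end{equation}

Call an arrow active in an ordering if its source stands to the left of its
target. Every ordering has an active arrow, and those with exactly one are the
rotations. Suppose an ordering has at least two. Consider the partial order
generated by the relative positions of the pairs joined by an arrow. All edges of
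the cycle, with at most one exception, are covering relations. So by exchanging
neighbours not joined by an arrow we can make the ends of some active arrow
adjacent. Then \eqref{move} lowers the number of active arrows and multiplies the
kernel by an element of the maximal ideal.

Now \eqref{serre}, completed at these distinct steps, is a linear relation with
constant coefficients among all orderings, with a common arbitrary kernel $f$.
The coefficient of $p\,p_k\cdots p_r$ is $1$. After the above reduction only
rotations remain, and this word carries $f$ times a unit. The claim follows.

\emph{Straightening.} Let $p^*$ be the first step of $x$, let
$s=(p_1,\dots,p_l)$ be a segment with $p_l=p^*$, and let $p\ne p^*$ be a step of
$x$. Then the word $p\,s$ is a combination of words that begin with a segment
whose last step is $p^*$. There are four cases.
\begin{enumerate}\itemsep=0pt
\item If there is no arrow from $s$ to $p$, move $p$ through $s$ by
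\eqref{move}.
\item If $p_1$ is the successor of $p$, then $p\,s$ is itself such a segment.
\item If $p=p_k$ with $k<l$, move $p$ past $p_1,\dots,p_{k-1}$, apply
\eqref{repeat}, and move the spare copy past $p_{k+2},\dots,p_l$.
\item If $p$ lies in another row and $p_k\to p$, then $p_k^\sharp=p_r$ lies in
$s$ by Lemma~\ref{arrows}(iii). Move $p$ past $p_1,\dots,p_{k-1}$ and pass to
the rotations \eqref{rot}. Then move $p_{r+1},\dots,p_l$ to the left until they
follow $p_r$. If $t=k$, the word now begins with $s$. If $t>k$, there is no arrow
from $(p_t,\dots,p_l)$ to $p_1,\dots,p_{k-1}$, and we move this segment to the
front.
\end{enumerate}

Given any word, apply this repeatedly, starting from the leftmost occurrence of
$p^*$. This brings a segment ending with $p^*$ to the front. Continue with the
rest of the word. We obtain words that consist of a head lying in the row of
$p^*$, followed by a tail without $p^*$.

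By the case of one letter and Proposition~\ref{local}(iii), the head is a sum of
elements $T_M(h)$. In each of them the groups containing $p^*$ come first. Add
the remaining groups to the tail. By induction on the length, the tail is a sum
of elements $T_{M'}(h')$. All segments left in the head precede all segments of
the tail, so the concatenations are again of the form $T_M(h)$. \qed

\section{The kernel of the difference operator realization}

\subsection{Integral form of the truncation relations}

Let $\bar\alpha$ be a word with letters $\alpha_a=(i_a,\varepsilon_a)$. Insert
$A_i(u)$ after its first $b$ currents, and move it to the left by \eqref{AX}.
Since $A_i(u)$ is a polynomial, the residue of the result against any
$g\in\KK[u]$ vanishes. Therefore
\begin{equation}\label{rho}
X[\bar\alpha;f\rho_{i,b,g}]=0,\qquad
\rho_{i,b,g}=\res_u\ g(u)A_i(u)\prod_{a\le b,\ i_a=i}
\frac{u-z_a[\varepsilon_ad_i]}{u-z_a[-\varepsilon_ad_i]},
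\end{equation}
for all $f\in\Gamma_0\otimes\cO_n$. Note that
$\rho_{i,b,g}\in\Gamma_0\otimes\cO_n$.

\begin{definition}
Let $\cN\subset\Gamma_0\otimes\cS_\nn$ be the span of the symbols of all the
elements $[\bar\alpha;f\rho_{i,b,g}]$. Let $\cK\subset\Gamma_0\otimes\cS_\nn$ be
the common kernel of the maps $\ev_\lambda$, for all $\lambda$ of content $\nn$.
\end{definition}

\begin{proposition}\label{key}
$\cN=\cK$.
\end{proposition}

We first look at the smallest case in which currents of both signs occur.

\begin{example}
Take the rational case with one node, $d=m=1$ and $A(u)=u-w$, and the two
currents $F(z)$, $E(z')$. No $\lambda$ has this content, so $\cK=\KK[w,z,z']$.
Taking $b=1$ and $g=1$ in the words $FE$ and $EF$, we see that $z-\frac12-w$ and
$z'+\frac12-w$ lie in $\cN$. Modulo these two elements, $b=2$ gives
\[
\res_u\ (u-w)\,\frac{(u-w-1)(u-w+1)}{(u-w)^2}=-1.
\]
Hence $\cN=\cK$. The freedom to interleave the two signs is used in the same way
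in the general proof.
\end{example}

\subsection{Proof of Proposition \ref{key}}

In a nonzero term of $\ev_\lambda\Sigma$, the first $b$ variables fill an initial
part of each string \eqref{string}. The product in \eqref{rho} then telescopes,
and its poles are distinct roots $w_{i,r}$ of $A_i(u)$. So $\rho_{i,b,g}$
vanishes on this term, and $\cN\subset\cK$.

Both spaces are finitely generated modules over the Noetherian ring
$\Gamma_0\otimes\Lambda_\nn$. It suffices to prove that their completions agree
at every maximal ideal. Such an ideal consists of a multiset $x$ of steps and of
values $w^0_{i,r}\in\GG$, up to permutation.

For a site $v=(i,a)$, let $c_v$ be the number of indices $r$ with $w^0_{i,r}=a$,
and let $\eta$ be the local coordinate of $u$ at $a$. Over $\widehat\Gamma_0$,
the polynomial $A_i(u)$ is the product of a monic polynomial $A_v(\eta)$ of
degree $c_v$ and a polynomial in $\eta$ with invertible constant term. The roots
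of $A_v$ are the local coordinates of those $c_v$ variables $w_{i,r}$. The ring
$\widehat\Gamma_0$ is the power series ring in the nonleading coefficients of all
the $A_v$. Proposition~\ref{local} remains true with coefficients in this ring,
since it can be applied to each coefficient separately. We put
$B_M=\widehat\Gamma_0\widehat\otimes\Lambda_M$.

For a multisegment $M$ of $x$, let
\[
P_v(\eta)=\prod_{s\in M,\ s\text{ starts at }v}(\eta-y_s),
\]
where segments of both signs are included. Let $I_M\subset B_M$ be the ideal
generated by the coefficients of the remainders of $A_v$ modulo $P_v$, for all
$v$.

\begin{lemma}\label{upper}
If $R\in\widehat\cK$ and $\varphi_{M'}R=0$ for all $M'>M$, then
$\varphi_MR\in\theta_MI_M$.
\end{lemma}

\begin{proof}
By Proposition~\ref{local}(ii) we have $\varphi_MR=\theta_Mh$ with $h\in B_M$. If
$\deg P_v>c_v$ for some $v$, the remainder is the monic polynomial $A_v$ itself.
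Then $I_M=B_M$ and there is nothing to prove.

Otherwise we can assign to the members $s$ of $M$ distinct indices $(i,r)$ such
that $s$ starts at $(i,w^0_{i,r})$. Let $\lambda_{i,r}$ be the length of $s$ taken
with its sign, and let $\lambda_{i,r}=0$ for unassigned indices. Sending $y_s$ to
the local coordinate of $w_{i,r}$ defines a homomorphism $\iota$ from $B_M$ to the
power series in these coordinates. The composition $\iota\varphi_M$ is the
completion of $\ev_\lambda$, so it kills $\widehat\cK$. Since distinct $y_s$ go
to distinct variables, $\iota(\theta_M)\ne0$. Hence $\iota(h)=0$.

It remains to see that $\ker\iota=I_M$. The ring $B_M$ is a power series ring in
the nonleading coefficients of the $A_v$ and the elementary symmetric functions
of the $y_s$ for each distinct segment. Division with remainder,
$A_v=P_vQ_v+R_v$, is an invertible change of coordinates. It replaces the
coefficients of $A_v$ by those of $R_v$ and the nonleading coefficients of $Q_v$.
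The map $\iota$ kills the coefficients of $R_v$. It sends the other coordinates
to the elementary symmetric functions of disjoint sets of variables, and these
are analytically independent.
\end{proof}

\begin{lemma}\label{lower}
For each $h\in I_M$ there is $N\in\widehat\cN$ with $\varphi_MN=\theta_Mh$ and
$\varphi_{M'}N=0$ for all $M'>M$.
\end{lemma}

\begin{proof}
Fix a site $v=(i,a)$ with $P_v\ne1$. Call a member of $M$ of sign $\varepsilon$
\emph{early} if the height of its last step exceeds $\varepsilon\hgt(a)$. Every
segment that starts at $v$ is early. No segment that ends at $v$ is early.

Among the groups of $\bar p_M$ of either sign, the early ones come first.
Interleave the two signs so that all early groups stand at the beginning, and let
$b$ be their total length. This does not change symbols, because $\zeta=1$
between opposite signs.

The expression $\rho_{i,b,g}$ is linear in $g$, and the kernel $f$ in
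\eqref{rho} is arbitrary. So we may allow the coefficients of $g$ to depend on
the variables $z$. For $k\ge0$ take
\[
g_k(u)=\eta^k\prod_l\,(u-z_l[-\varepsilon_ld_i]),
\]
where $l$ runs over those places $l\le b$ with $i_l=i$ whose steps do not start
at $v$. Put $\rho_k=\rho_{i,b,g_k}$. It is symmetric in each block. For
$h'\in B_M$ the element
\[
N=\Sigma[\bar p_M;h'\rho_k\,\omega_M]
\]
lies in $\widehat\cN$. By Proposition~\ref{local}(i), it is killed by
$\varphi_{M'}$ for $M'>M$, and $\varphi_MN=\theta_Mh'\rho_k|_M$.

We compute $\rho_k|_M$. The factors left in the denominator belong to the steps
of early segments that start at $v$. Such a step is either the first step of a
segment starting at $v$, or it follows a step of the same segment that ends at
$v$. In the second case its factor cancels against the numerator of the preceding
step. Since no early segment ends at $v$, this uses up all the numerator factors
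of steps ending at $v$. Thus
\[
\rho_k|_M=\res_\eta\ \eta^k\,U(\eta)\,\frac{A_v(\eta)}{P_v(\eta)},
\]
where $U\in B_M[\eta]$ does not depend on $k$ and has invertible constant term.

These residues, for $k\ge0$, generate the smallest ideal modulo which $P_v$
divides $UA_v$. The polynomial $U$ is invertible in the local ring
$B_M[\eta]/(P_v)$. So this is the ideal generated by the coefficients of the
remainder of $A_v$ modulo $P_v$. Summing over $k$ and $v$ proves the lemma.
\end{proof}

Now let $0\ne R\in\widehat\cK$, and let $M$ be the largest multisegment with
$\varphi_MR\ne0$. By Lemmas~\ref{upper} and \ref{lower} there is
$N\in\widehat\cN\subset\widehat\cK$ such that $\varphi_{M'}(R-N)=0$ for all
$M'\ge M$. After finitely many such subtractions all the maps $\varphi_M$ vanish
on the remainder, which is therefore zero. Hence $\widehat\cK=\widehat\cN$. \qed

\subsection{Defining relations}

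\begin{theorem}\label{main}
For every truncated current algebra the homomorphism $\Phi$ is injective. In
particular, for every simple Lie algebra, all $m_i\ge0$, every shift and all
values of the parameters, the truncation ideal $J$ is the whole kernel of the
difference operator realization of the shifted Yangian $Y_\mu$. The same holds
for the shifted quantum affine algebra $U_\mu$ when $q$ is not a root of unity.
\end{theorem}

\begin{proof}
Let $y\in\cY_n$ and $\Phi(y)=0$. We show that $y\in\cY_{n-1}$, which by induction
gives $y=0$. For $n=0$ this is property (d). In general write
\[
y\equiv\sum_\nn XT_\nn\pmod{\cY_{n-1}},\qquad T_\nn\in\Gamma\otimes\cT_\nn,
\]
where $\nn$ runs over the contents of length $n$. Elements of $\cY_{n-1}$ do not
contribute to the coefficients of $D^\lambda$ with $\sum|\lambda_{i,r}|=n$. By
Lemma~\ref{lead}, $\ev_\lambda\Sigma T_\nn=0$ for all $\lambda$ of content $\nn$.

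The ring $\Gamma$ has a basis over $\Gamma_0$ that is linearly independent over
$\KK(w_{i,r})$. One takes a basis of $\kk$ and, in the trigonometric case,
multiplies it by the squarefree products of the $\kappa_i$ with $m_i>0$.
Expanding in this basis, we find that $\Sigma T_\nn\in\Gamma\cK$. By
Proposition~\ref{key} there is a $\Gamma$-linear combination $T'_\nn$ of the
elements $[\bar\alpha;f\rho_{i,b,g}]$ with the same symbol as $T_\nn$. We have
$XT'_\nn=0$ by \eqref{rho}, and $X(T_\nn-T'_\nn)\in\cY_{n-1}$ by
Lemma~\ref{drop}.
\end{proof}

The image of $Y_\mu$ in $\cD$ is the quantized Coulomb branch at $\hbar=1$. This
is proved in \cite{BFN,W} for types $ADE$, and in \cite{NW} for the other finite
types, using Coulomb branches with symmetrizers. So \eqref{quad}--\eqref{HA},
with polynomial $A_i(u)$, are defining relations of this algebra. In the same
way, the theorem determines the kernel of the maps to $K$-theoretic Coulomb
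branches studied in \cite{FT,FT2,VV}, over a field in which $q$ is not a root of
unity.

It also follows that $Y_\mu/J$ and $U_\mu/J$ have no zero divisors. A
$Y_\mu$-module, whether or not it is a weight module, descends to the Coulomb
branch exactly when all $A_i(u)$ act on it as polynomials.

\subsection{Loops and multiple edges}

Take any finite graph with vertex set $I$, and put $d_i=1$. Each edge, including
each loop, gives two opposite oriented edges $e$ and $\bar e$. Attach to them
translations $t_e$ and $t_{\bar e}=t_e^{-1}$ of $\GG$, called masses. Assume
that distinct oriented edges with the same source and target have distinct
masses, and that the group generated by the masses contains no shift $[n]$ with
$n\ne0$. Independent masses satisfy both conditions. For $\alpha=(i,\pm)$ and
$\beta=(j,\pm)$, replace \eqref{zeta} by
\begin{equation}\label{zetag}
\zeta_{\alpha\beta}(z,z')=\upsilon_{\alpha\beta}(z,z')
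\left(\frac{z[\mp2]-z'}{z-z'}\right)^{\delta_{ij}}
\prod_{e\colon i\to j}\big(t_e(z)[\pm1]-z'\big),
\end{equation}
where the $\upsilon_{\alpha\beta}$ are arbitrary units of $\cO_2$.

\begin{theorem}\label{graphs}
Let $(\cY,\Phi)$ satisfy {\rm(b)}, {\rm(c)} and {\rm(d)} of
Definition~\ref{tca}. Suppose that the currents of each sign satisfy the
relations of the shuffle algebra of \eqref{zetag}, that is, $XT=0$ whenever $T$
involves one sign only and $\Sigma T=0$. Then $\Phi$ is injective.
\end{theorem}

\begin{proof}
By the second condition on the masses, we can choose $\hgt$ invariant under all
$t_e$, and loops give no arrows within a row. By the first condition all zeros
of \eqref{zetag} are simple. If $p\to p'$ comes from $e$, then $p'$ is higher
than $p$ by one, and $\bar e$ gives an arrow from $p'$ to the successor of $p$.
Thus Lemma~\ref{arrows} holds, with $p^\sharp$ the successor of $p$.

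The hypothesis replaces Proposition~\ref{nondeg}, and it includes \eqref{exch}.
The proofs of Lemmas~\ref{drop} and \ref{lead}, of Propositions~\ref{local} and
\ref{key}, and of Theorem~\ref{main} use no other properties of $\zeta$.
\end{proof}

\section{Conclusions}\label{concl}

The proof depends on the shift having infinite order, so that the steps of a
segment are distinct and have a definite last one. It says nothing about roots
of unity, and the statement has no direct classical analogue. For example, take
type $E_8$, $\mu=0$, and the slice attached to the highest coroot. All $m_i$ are
then at least $2$, so the Poisson ideal generated by the truncation relations
begins in degree $3$. But the slice is the closure of the minimal nilpotent
orbit, whose equations are quadratic (cf.\ \cite{BHY}). By Theorem~\ref{main} the
quantum ideal nevertheless contains lifts of these equations.

For the Rees algebras over $\KK[\hbar]$, the theorem therefore describes the
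kernel as the $\hbar$-saturation of the truncation ideal. Finding explicit
generators of this saturation remains open.

\end{document}
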